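\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}

\title{Explicit two-deletion codes with redundancy approaching\\ the sphere-packing bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $\eps>0$ we construct binary codes of length $n$ that correct two deletions with redundancy $(2+\eps)\log_2 n$ and have deterministic polynomial-time encoders and decoders. The coefficient $2$ is optimal. The best coefficients in the literature were $4$ for explicit codes and $3$ for arbitrary codes. Our codes in fact correct any two insertions, deletions or substitutions. We also obtain explicit codes with coefficient $4+\eps$ for three deletions and $6+\eps$ for four deletions, again below the published existential bounds. The construction uses a polynomial-time parsing of a string into numbered blocks in which every edit changes only two neighboring blocks, followed by two check sums whose coefficients come from a totally real number field of degree $\Theta(\log n)$.
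\end{abstract}

\tableofcontents

\section{Introduction}

A code $C\subseteq\{0,1\}^n$ corrects $k$ deletions if no string of length $n-k$ is a subsequence of two different codewords. Its redundancy is $n-\log|C|$ (logarithms are to base $2$). An \emph{edit} is an insertion, a deletion or a substitution of one bit, and $C$ corrects $k$ edits if distinct codewords are at edit distance more than $2k$. Throughout, $k$ is fixed and $n$ grows. Levenshtein~\cite{Lev66} showed that the least redundancy $\mathrm{red}(n,k)$ of a $k$-deletion code satisfies
\[ k\log n-O_k(1)\ \le\ \mathrm{red}(n,k)\ \le\ 2k\log n+O_k(1). \]
The lower bound is a sphere-packing argument and the upper bound is greedy. For $k=1$ the Varshamov--Tenengolts codes~\cite{VT65} meet the lower bound. For larger $k$ one would like to know the true coefficient of $\log n$, and to attain it with an \emph{explicit} code. By this we mean a code that can be encoded and decoded in deterministic polynomial time.

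Explicit codes of redundancy $O_k(\log n)$ were first found by Brakensiek, Guruswami and Zbarsky~\cite{BGZ18}. For two deletions, Guruswami and H{\aa}stad~\cite{GH21} reached the greedy coefficient $4$ and asked whether it can be beaten. Three recent papers~\cite{BWHV26,GSY26,XC26} reach the coefficient $2k$ explicitly for every $k$. En~Gad~\cite{EG26} proved that codes with coefficient $2k-1$ exist. Xie and Chen~\cite{XC26} ask for explicit codes that attain En~Gad's bound and, as a more ambitious goal, for explicit codes that attain the leading term of the sphere-packing bound.

\medskip\noindent\textbf{Our results.}
For two errors we show that explicit codes come arbitrarily close to the sphere-packing coefficient. Each theorem below holds for all sufficiently large $n$.

\begin{theorem}\label{thm:two}
For every $\eps>0$ there is an explicit code $C\subseteq\{0,1\}^n$ of redundancy at most $(2+\eps)\log n$ that corrects two edits, and in particular two deletions.
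\end{theorem}

For three and four deletions the same tools improve En~Gad's existential coefficients $5$ and $7$ by almost one.

\begin{theorem}\label{thm:three}
For $k\in\{3,4\}$ and every $\eps>0$ there is an explicit code $C\subseteq\{0,1\}^n$ of redundancy at most $(2k-2+\eps)\log n$ that corrects $k$ deletions.
\end{theorem}

On the way we make En~Gad's bound explicit for every $k$, up to $\eps$.

\begin{theorem}\label{thm:all}
For every $k\ge 1$ and $\eps>0$ there is an explicit code $C\subseteq\{0,1\}^n$ of redundancy at most $(2k-1+\eps)\log n$ that corrects $k$ edits.
\end{theorem}

The first ingredient is a way of cutting a string into blocks of length about $n^\eta$ so that an edit changes at most two adjacent blocks, while every other block keeps both its content and its \emph{index}. Cutting at fixed positions does not achieve this, since a deletion shifts the content of all later blocks. Neither does cutting at a marker pattern, since destroying a marker renumbers all later blocks. We choose the cuts by a recursion in which each choice wins by a margin that a few edits cannot erase. The choice by random perturbation comes from low-diameter decompositions~\cite{MPX13} and the exponential mechanism~\cite{MT07}. Used on the whole string at once, it would take exponential time. The recursion works because combining $B$ pieces costs only a factor $O(\log B)$ in the margin.

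The second ingredient is a sketch for the resulting sequence of blocks. Its main part is a linear and a quadratic check sum. Combining two such equations with Behrend's convexity argument~\cite{Beh46} goes back to Ruzsa~\cite{Ruz93}. The closest recent result is due to Yekhanin~\cite{Yek26}, who corrects two substitutions over any fixed alphabet with $2\log n+O(\sqrt{\log n})$ redundant bits. In our setting the alphabet has polynomial size and each error occupies two positions. We take the coefficients from a number field with so many real embeddings that every error pattern lacking a certain symmetry gives a convex equation in one of them. Making an equation convex by ordering the symbols suitably is an idea from Alon's work on testing subgraphs~\cite{Alo02}. The fields we need were used for other codes by Lenstra~\cite{Len86} and Guruswami~\cite{Gur03}.

The exponents in our running times depend on $\eps$ and are very large, so the codes are not practical. We do not know whether $\eps\log n$ in Theorem~\ref{thm:two} can be replaced by $O(\log\log n)$, and we do not determine the optimal coefficient for any $k\ge3$.

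\medskip\noindent\textbf{Outline.}
Section~\ref{sec:prelim} reduces the construction of codes to that of sketches. Section~\ref{sec:parse} gives the parsing and deduces Theorem~\ref{thm:all}. Theorem~\ref{thm:two} is proved in Section~\ref{sec:two} and Theorem~\ref{thm:three} in Section~\ref{sec:three}.

\section{Preliminaries}\label{sec:prelim}

We extend strings by zeros in both directions when convenient. One edit changes the content of a fixed interval of positions by at most two edits. Hence if two strings are at edit distance at most $K$, their restrictions to any interval are at edit distance at most $2K$.

\subsection{Reduction to seeded sketches}

Fix the error model, either $k$ deletions or $k$ edits. Two distinct strings of equal length are \emph{confusable} if errors of this kind can turn them into the same string. Put $L=\lceil 2\log n\rceil+1$. A string $x\in\{0,1\}^n$ is \emph{repeat-free} if its $n-L+1$ substrings of length $L$ are distinct.

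\begin{definition}
A \emph{seeded sketch} is a polynomial-time function $s_\sigma(x)$ of $x\in\{0,1\}^n$ and a seed $\sigma$ of $O(\log n)$ bits with the following property. For every repeat-free $x$, at least half of the seeds satisfy $s_\sigma(x')\ne s_\sigma(x)$ for all $x'$ confusable with $x$.
\end{definition}

The seed costs almost nothing, because the choice among the good seeds can carry part of the message. This idea is from~\cite{BWHV26,XC26}, and the masking step in the next proof is from~\cite{CJLW18}.

\begin{lemma}\label{lem:reduce}
If there are seeded sketches of at most $c\log n$ bits for all large $n$, then there are explicit codes of redundancy $c\log n+O(\log\log n)$ for all large $n$, in the same error model.
\end{lemma}

\begin{proof}
Let $G(\tau)\in\{0,1\}^n$ be a generator of bias $1/(2n^2)$ with a seed $\tau$ of $O(\log n)$ bits~\cite{NN93}. For a message $v\in\{0,1\}^n$ put $x=v\oplus G(\tau)$. Equality of two given substrings of $x$ of length $L$ is a system of $L$ independent affine equations over $\F_2$, so it has probability at most $2^{-L}+1/(2n^2)\le n^{-2}$. Thus $x$ is repeat-free for at least half of the $\tau$. For at least a quarter of the pairs $(\tau,\sigma)$, therefore, $s_\sigma$ separates $x$ from all strings confusable with it.

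The encoder lists these pairs by exhaustive search and uses $|\tau|+|\sigma|-2$ further message bits to select one. It outputs $x$ followed by an encoding of $(\tau,\sigma,s_\sigma(x))$ in a greedy code of edit distance more than $4k$. This short code has length $O(\log n)$ and redundancy $O(\log\log n)$. To obtain a prescribed total length, first fix the lengths of the seeds and the sketch in terms of it, padding the seeds with unused bits, and then choose $n$.

If two codewords are confusable, their suffixes are within edit distance $4k$, and so are equal. Removing a common suffix preserves confusability. Their first parts are then confusable and have the same sketch, contrary to the choice of the seeds. The decoder enumerates the polynomially many strings that could have produced the received word. For each one it reads the suffix, removes the mask, and checks whether the encoder produces that string.
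\end{proof}

\subsection{Fingerprints, power sums and bursts}

We use two standard sketches. The first is a form of syndrome compression~\cite{SGB20}.

\begin{fact}\label{fact:finger}
For fixed $K$, strings of length at most $\ell$ have polynomial-time fingerprints of $O_K(\log\ell)$ bits that separate any two distinct strings of equal length at edit distance at most $2K$.
\end{fact}

Indeed, view a string $z$ as an integer. Take the least prime $\pi$ modulo which $z$ differs from all its $\ell^{O(K)}$ neighbors, and output $(\pi,z\bmod\pi)$. The second sketch comes from Newton's identities.

\begin{fact}\label{fact:newton}
Let $p>t$ be prime. Two multisets in $\F_p$ of the same size, at most $t$, are equal if their first $t$ power sums are equal.
\end{fact}

Our parsing will turn edits into errors of the following kind.

\begin{definition}
Sequences $u,u'\in[q]^n$ \emph{differ in $K$ bursts} if $u\ne u'$ and the positions where they differ are covered by $K$ sets of the form $\{j,j+1\}$. A \emph{$K$-burst sketch} is a function on $[q]^n$ that separates all such pairs.
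\end{definition}

We apply burst sketches to shorter sequences by padding. Varshamov's greedy argument gives a first example.

\begin{lemma}\label{lem:greedy}
For fixed $K$ and $2\le q\le n$ there is a polynomial-time $K$-burst sketch of $(K-1)\log n+O_K(\log q)$ bits.
\end{lemma}

\begin{proof}
The sketch is $\sum_j f(j,u_j)\bmod Q$. Choose the values $f(j,s)$ in lexicographic order of $(j,s)$. Each pattern of differences forbids one value for the last pair $(j,s)$ that it involves. A given pair is involved in $O_K(n^{K-1}q^{4K})$ patterns, so some $Q$ of this order suffices.
\end{proof}

\section{A parsing in which edits stay local}\label{sec:parse}

An edit at position $e$ that changes the length by $\lambda\in\{-1,0,1\}$ turns $x$ into a string $\tilde x$ with $\tilde x_i=x_i$ for $i<e$ and $\tilde x_{i+\lambda}=x_i$ for $i>e$. A \emph{cut} is an integer $p$, which we think of as lying between bits $p$ and $p+1$. A cut $p$ computed from the string is \emph{carried} by the edit if its value for the new string is $p$ when $p<e$, and $p+\lambda$ when $p\ge e$.

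\begin{theorem}\label{thm:parse}
Fix $K\ge1$ and $0<\eta<1/2$. For large $n$ there are an integer $m$, with $N:=n/(m+1)=\Theta(n^\eta)$, and a polynomial-time algorithm with the following properties. Given a string $z$ of length within $K$ of $n$ and a seed of $O(\log n)$ bits, it outputs cuts $p_1(z),\dots,p_m(z)$ with $|p_j(z)-jN|\le N/4$. For every repeat-free $x\in\{0,1\}^n$, at least $3/4$ of the seeds are \emph{stable for $x$}. This means that for every $z$ at edit distance less than $K$ from $x$, every edit of $z$, at any position $e$, carries all cuts $p_j$ with $|e-jN|\ge N/2$.
\end{theorem}

Choose a constant $B$ so large that $\beta=\lceil2\ln(40B)\rceil$ satisfies $160\beta\le B^{\eta/10}$. Let $m=B^H$ be the largest power of $B$ not exceeding $n^{1-\eta}/2$. For $0\le h\le H$ put
\[ r_h=(K+1)(160\beta)^{H-h},\quad w=\lceil n^{\eta/4}\rceil^2,\quad W=\Lambda w,\quad J=8\Lambda L\sqrt w,\quad \rho_h=5hW, \]
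where $\Lambda\ge4$ is an integer constant chosen in Lemma~\ref{lem:anchorprob}. Since $r_0=O(n^{\eta/10})$, for large $n$ we have
\begin{equation}\label{eq:params}
r_0J\le w,\qquad 4Lr_0\le\sqrt w,\qquad \rho_H+1\le N/4 .
\end{equation}

A \emph{site} is a pair $(x,g)$ consisting of any string and an integer. A \emph{move} is either an edit of $x$ with $g$ fixed, or a \emph{shift} of $g$ by at most $J$ with $x$ fixed. The reverse of a move is a move.

\subsection{Anchors}

We first show how to place a single cut near a position $g$. Given $\xi:\{0,1\}^L\to\{\pm1\}$, let
\[ V_x(p)=\sum_{i=p+1}^{p+w}\xi(x_i\cdots x_{i+L-1}). \]
An edit replaces at most $L+1$ members of this multiset of $w$ substrings, so it changes each $V_x(p)$ by at most $4L$. For an integer constant $\theta$, call $p$ \emph{high} if $|V_x(p)|\ge(\theta+1)\sqrt w$ and \emph{low} if $|V_x(p)|\le\theta\sqrt w$. Let $\pi_x(p)$ be the number $\theta+1-|V_x(p)|/\sqrt w$ truncated to $[0,1]$. It is $0$ at high points and $1$ at low points. The \emph{anchor} of the site is the integer
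\[ A(x,g)=\max_{|p-g|\le W}\bigl(p-2W\pi_x(p)\bigr)\ \in\ [g-3W,\,g+W]. \]
The \emph{depth} of the site is the largest integer $s\in[1,r_0]$ for which
\begin{enumerate}
\item[(i)] some $p$ with $|p-g|\le W-sJ$ has $|V_x(p)|\ge(\theta+1)\sqrt w+4Ls$, and
\item[(ii)] every $p$ with $W-sJ\le|p-g|\le W+sJ$ has $|V_x(p)|\le\theta\sqrt w-4Ls$.
\end{enumerate}
If there is no such $s$, the depth is $0$. The anchor and the depth depend only on bits within $2W$ of $g$.

\begin{lemma}\label{lem:anchor}
A move changes the depth by at most $1$, and an edit changes the anchor by at most $J$. If the depth is at least $2$, then the anchor is within $W$ of $g$, it is unchanged by a shift, and it is carried by every edit at a position $e$ with $|e-g|>4W$.
\end{lemma}

\begin{proof}
If (i) and (ii) hold for $s$ before a move, they hold for $s-1$ after it. An edit changes each $2W\pi_x(p)$ by at most $2W\cdot4L/\sqrt w=J$. This proves the first sentence.

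If the window $[g-W,g+W]$ contains a high point, the anchor is at least $g-W$. A low point contributes at most $g-W$, so low points may then be omitted from the maximum. When the depth is positive, the windows before and after a shift share a high point and differ only in low points. Their anchors are therefore equal.

An edit at $e>g+4W$ changes nothing that the anchor reads. For $e<g-4W$ we have $A(\tilde x,g+\lambda)=A(x,g)+\lambda$. The site $(\tilde x,g)$ has positive depth, so this number is also $A(\tilde x,g)$.
\end{proof}

\begin{lemma}\label{lem:anchorprob}
There are constants $\theta,b,\Lambda$, depending only on $B$, for which the following holds when the values of $\xi$ are uniform and $4b$-wise independent. Let $x$ be repeat-free and $[g_0-2W,g_0+2W]\subseteq[1,n]$. With probability at least $1-1/(20B)$, every site $(x,g)$ with $|g-g_0|\le w$ has depth $r_0$.
\end{lemma}

\begin{proof}
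By \eqref{eq:params} it is enough that $|V_x(p)|\le(\theta-1)\sqrt w$ for all $p$ within $2w$ of $g_0\pm W$, and that $|V_x(g_0+iw)|\ge(\theta+2)\sqrt w$ for some $0\le i\le\Lambda-2$. As $x$ is repeat-free, the signs at different positions are $4b$-wise independent.

Near either end, $V_x(p)$ is a difference of two partial sums of a fixed sequence of $5w$ signs. A sum of $2^i$ signs has fourth moment at most $3\cdot4^i$. The largest absolute sum over a dyadic interval of length $2^i$ therefore has $L^4$ norm at most $(15w2^i)^{1/4}$. Summing over $i$, the largest absolute partial sum has $L^4$ norm $O(\sqrt w)$. So for a large $\theta$ the first requirement fails with probability at most $1/(40B)$.

The variables $V_x(g_0+iw)^{2b}/w^b$ are uncorrelated and have variance $O_b(1)$. Their common mean tends to $(2b-1)!!$. Choose $b$ with $(2b-1)!!>2(\theta+2)^{2b}$. By Chebyshev's inequality, if $\Lambda$ is large then their average exceeds $(\theta+2)^{2b}$ with probability at least $1-1/(40B)$. This gives the second requirement.
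\end{proof}

\subsection{The recursion}

The level-$h$ parser takes a site $(x,a)$ and a seed from a set $\Sigma_h$. It returns cuts $p_0,\dots,p_{B^h-1}$ and a \emph{margin} $\mu\in[0,r_h]$. A seed in $\Sigma_0$ has $O(\log n)$ bits and specifies a $4b$-wise independent function $\xi$. For $h\ge1$, a seed in $\Sigma_h$ is a seed $\sigma'\in\Sigma_{h-1}$ followed by a constant number of new bits. Thus every seed specifies a function $\xi$ through its initial bits. We take all seed lengths to be even.

The seed $\sigma'$ also specifies a \emph{menu} $\sigma^1,\dots,\sigma^\Delta\in\Sigma_{h-1}$, namely its neighbors in a constant power of the Gabber--Galil expander~\cite{GG81} on $\Sigma_{h-1}$. By the expander mixing lemma, we can choose the constant $\Delta$ so that
\begin{equation}\label{eq:menu}
\Pr_{\sigma'}\bigl[\text{fewer than half of the }\sigma^i\text{ lie in }S\bigr]\le\frac1{20B(2\Lambda+1)}
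\end{equation}
for every $S\subseteq\Sigma_{h-1}$ of density at least $3/4$.

The new bits specify rational numbers $\gamma_\tau$ for $\tau\in[\Delta]^B$. They approximate independent Gumbel variables, which have distribution function $\exp(-e^{-t})$. Precisely, we require a coupling under which, with probability at least $19/20$, every $\gamma_\tau$ is within $1/80$ of its Gumbel variable. A constant number of bits suffices for this.

At level $0$ the parser returns the single cut $a$ and the margin $r_0$. At level $h\ge1$ it proceeds as follows.
\begin{enumerate}
\item For $0\le j<B$, put $g_j=a+\lfloor jB^{h-1}N\rfloor$. Compute the anchor $c_j$ and the depth $d_j$ of $(x,g_j)$. We call the site $(x,c_j)$ \emph{child $j$}.
\item Run the level-$(h-1)$ parser on each child $j$ with each seed $\sigma^i$ of the menu. Let $\mu_{j,i}$ be the margin returned.
\item Give $\tau=(\tau_0,\dots,\tau_{B-1})\in[\Delta]^B$ the score $\sum_j\mu_{j,\tau_j}+r_{h-1}\gamma_\tau/\beta$. Let $\tau^*$ have the highest score, with ties broken lexicographically. Let $\mathrm{gap}$ be its lead over the best other score.
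\item Return, in order of $j$, the cuts found for child $j$ with seed $\sigma^{\tau^*_j}$, and the margin
\[ \mu=\min\Bigl\{\,r_h,\ \min_j d_j,\ \tfrac12\min_j\mu_{j,\tau^*_j},\ \tfrac14\,\mathrm{gap}\Bigr\}. \]
\end{enumerate}
At level $H$ the seed has $O(\log n)$ bits, and there are $O((B\Delta)^H)=n^{O(1)}$ calls in all.

Since $c_j$ is within $5W$ of $a+jB^{h-1}N$, induction gives $|p_i-a-iN|\le\rho_h$. It also shows that $\mu$ and the numbers $p_i-a$ are functions of the seed and of the bits $x_{a+t}$ with $-\rho_h\le t\le(B^h-1)N+\rho_h$.

\begin{lemma}\label{lem:lipschitz}
For every level, seed and site, a move changes the margin by at most $1$. If $h\ge1$ and $\mu>1$, then a shift changes no cut, and an edit at $e$ carries every cut $p_i$ with $|e-a-iN|>\rho_h$.
\end{lemma}

\begin{proof}
We use induction on $h$, the case $h=0$ being trivial. Moves are reversible and margins are nonnegative. For the first claim it is thus enough to show that a margin $\mu>1$ drops by at most $1$. So assume $\mu>1$. Then $d_j\ge2$ and $\mu_{j,\tau_j^*}>2$ for all $j$, and $\mathrm{gap}>4$.

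By Lemma~\ref{lem:anchor}, a shift of $a$ changes no anchor and changes each depth by at most $1$. This settles the case of a shift.

Now consider an edit at $e$. The bits read by child $j$, and its cuts, lie in
\[ I_j=\bigl[\,a+jB^{h-1}N-\rho_h,\ \ a+((j+1)B^{h-1}-1)N+\rho_h\,\bigr]. \]
By \eqref{eq:params} these intervals are disjoint. If $e\notin I_j$, then $|e-g_j|>4W$ and $c_j$ is carried. Child $j$ then sees the same bits as before relative to $c_j$, so its margins are unchanged and its cuts are carried.

There is at most one $j$ with $e\in I_j$. That child undergoes two moves, namely the edit followed by a shift to its new anchor. Each of its margins, and hence each score, changes by at most $2$. It follows that $\tau^*$ still wins and that each term in the definition of $\mu$ drops by at most $1$.

It remains to consider the cuts of this child. If $h=1$, nothing is claimed about its single cut. If $h\ge2$, its margin under the selected seed exceeds $1$ before each of the two moves. By induction, the edit carries its $i$th cut whenever $|e-c_j-iN|>\rho_{h-1}$, and the shift changes nothing. As $c_j$ is within $5W=\rho_h-\rho_{h-1}$ of $a+jB^{h-1}N$, this proves the lemma.
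\end{proof}

\begin{lemma}\label{lem:margin}
Let $x$ be repeat-free and $[a_0-\rho_h,\,a_0+(B^h-1)N+\rho_h]\subseteq[1,n]$. For at least $3/4$ of the seeds in $\Sigma_h$, every site $(x,a)$ with $|a-a_0|\le w$ has margin $r_h$.
\end{lemma}

\begin{proof}
Again $h=0$ is trivial. Let $h\ge1$, write $r=r_{h-1}$, and compute the $g_j$ from $a_0$. By Lemma~\ref{lem:anchorprob}, except with probability $1/20$, all depths $d_j$ equal $r_0$ for all $a$ under consideration. By Lemma~\ref{lem:anchor} the anchors are then the same for all these $a$, and $c_j$ is within $w$ of one of the points $g_j+iw$ with $|i|\le\Lambda$.

These $B(2\Lambda+1)$ points do not depend on the seed. The induction hypothesis applies to each of them and gives a subset of $\Sigma_{h-1}$ of density at least $3/4$. By \eqref{eq:menu}, except with probability $1/20$, each of these subsets contains at least half of the menu. Fix $\sigma'$ outside the two exceptional events. For each $j$, at least half of the $\mu_{j,i}$ then equal $r$.

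Suppose first that the $\gamma_\tau$ are exact Gumbel variables, and put $s_\tau=(\beta/r)\sum_j\mu_{j,\tau_j}$. The maximizer of $s_\tau+\gamma_\tau$ equals $\tau$ with probability proportional to $e^{s_\tau}$. This is a product distribution, so for each $j$
\[ \Pr\bigl[\mu_{j,\tau_j^*}<r/2\bigr]\le\frac{\Delta e^{\beta/2}}{(\Delta/2)e^{\beta}}\le\frac1{20B}. \]
By the same rule, $s_\tau+\gamma_\tau$ exceeds all the other values by at least $1/20$ with probability
\[ \frac{e^{s_\tau-1/20}}{e^{s_\tau-1/20}+\sum_{\tau'\ne\tau}e^{s_{\tau'}}}\ \ge\ \frac{19}{20}\cdot\frac{e^{s_\tau}}{\sum_{\tau'}e^{s_{\tau'}}}. \]
Summing over $\tau$, we get $\mathrm{gap}\ge r/(20\beta)$ with probability at least $19/20$.

Now pass to the rational $\gamma_\tau$. Except with a further probability $1/20$, the winner stays the same and $\mathrm{gap}\ge r/(40\beta)=4r_h$. Outside five events of probability at most $1/20$ each, the margin is therefore $r_h$.
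\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:parse}]
Run the level-$H$ parser on $(z,\lfloor N\rfloor)$ and number the cuts from $1$. By Lemma~\ref{lem:margin}, the margin of $x$ is $K+1$ for at least $3/4$ of the seeds. For such a seed, Lemma~\ref{lem:lipschitz} shows that every $z$ at distance less than $K$ from $x$ has margin at least $2$. The same lemma and \eqref{eq:params} then give the conclusion.
\end{proof}

\subsection{From edits to bursts}\label{sec:tobursts}

The cuts divide $z$ into blocks numbered $0,\dots,m$. Let $u(z)$ be the sequence that records the length and the fingerprint (Fact~\ref{fact:finger}) of each block. Its alphabet has size $q=n^{O_K(\eta)}$.

\begin{lemma}\label{lem:bursts}
Let $x\ne x'$ have length $n$ and edit distance at most $K$. Then $u(x)\ne u(x')$. If the seed is stable for $x$, the two sequences differ in $K$ bursts.
\end{lemma}

\begin{proof}
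If $u(x)=u(x')$, corresponding blocks occupy the same positions. They are then within edit distance $2K$ and have the same fingerprint, so they are equal. This contradicts $x\ne x'$.

For the second claim, consider one of the edits on a shortest path from $x$ to $x'$. Let $j^*\in[m]$ be such that $j^*N$ is nearest to its position. The cuts $p_j$ with $j<j^*$ lie before the edit, those with $j>j^*$ lie after it, and all of them are carried. So only blocks $j^*-1$ and $j^*$ can change.
\end{proof}

A $2k$-burst sketch of $u(x)$ is therefore a seeded sketch for $k$ edits. Taking $\eta$ small, Lemmas~\ref{lem:greedy} and~\ref{lem:reduce} now prove Theorem~\ref{thm:all}.

\section{Codes for two edits}\label{sec:two}

By Lemmas~\ref{lem:bursts} and~\ref{lem:reduce}, Theorem~\ref{thm:two} follows from the first half of the next theorem. Notation in this section is independent of Section~\ref{sec:parse}.

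\begin{theorem}\label{thm:burst}
For every $\eps>0$ there is $\eta'>0$ such that, for large $n$ and $q\le n^{\eta'}$, there are a $4$-burst sketch of $(2+\eps)\log n$ bits and a $3$-burst sketch of $(1+\eps)\log n$ bits on $[q]^n$. Both are computable in polynomial time.
\end{theorem}

Fix an integer $d\ge520/\eps$, and then a small $\nu>0$. Let $D$ be the largest power of two not exceeding $\nu\log n$. Except in running times, \emph{implied constants in this section depend only on $d$}. In particular they do not depend on $\nu$ or on the prime and the field chosen below. For sufficiently large constants $C_1$ and $C_2$ of this kind, put
\[ M=\bigl\lceil C_1n^{1/(dD)}\bigr\rceil,\qquad Y=M^{(d+2)D}\,2^{C_2D}. \]
Let $\Delta_0$ be a fixed product of $20$ distinct primes congruent to $1$ modulo $4$, and take a prime $p\in(Y,2Y]$ with $p\equiv1\pmod{\Delta_0}$. Note that $M^D=n^{1/d}2^{O(D)}$ and $p=n^{1+2/d}2^{O(D)}$.

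\subsection{The number field}

We use the Golod--Shafarevich criterion with prescribed splitting (see~\cite{TV02,Gur03}). Let $S$ be a finite set of places of a number field, including the infinite ones. Let $d_1$ and $d_2$ be the $2$-ranks of the $S$-class group and of the $S$-unit group. If $d_1\ge2+2\sqrt{d_2+1}$, then the field has an infinite unramified Galois pro-$2$ extension in which every place of $S$ splits completely.

The prime $p$ splits in $\Q(\sqrt{\Delta_0})$. Let $S$ consist of the two real places and the two primes above $p$. Then $d_2=4$, and genus theory gives $d_1\ge18-2$. Hence there is a tower of quadratic extensions
\[ \Q=\K_0\subset\K_1=\Q(\sqrt{\Delta_0})\subset\K_2\subset\dots\subset\K \]
in which $\K$ is totally real, has degree $D$ and discriminant $\Delta_0^{D/2}$, and $p$ splits completely. Let $\cO$ be the ring of integers of $\K$. Write $\gamma\mapsto\bar\gamma\in\F_p$ for reduction modulo a prime above $p$.

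The $D$ real embeddings identify $\cO$ with a lattice in $\R^D$. For $v\in\R^D$ put
\[ \|v\|=\Bigl(\frac1D\sum_iv_i^2\Bigr)^{1/2},\qquad h(v)=\frac1D\sum_i\log\max(1,|v_i|). \]
Call $v$ \emph{small} if $h(v)=O(1)$. A sum or product of $O(1)$ small elements is small. We also have $h(v)\le\log(1+\|v\|)$, and $|\mathrm{Norm}(\gamma)|\le2^{Dh(\gamma)}$ for $\gamma\in\K$.

\begin{lemma}\label{lem:geometry}
\begin{enumerate}
\item[(a)] For an integer $T\ge1$ and $c\ge0$, at most $(20\cdot4^cT)^D$ elements $\gamma\in\cO$ have $h(\gamma/T)\le c$.
\item[(b)] Let $C_0=\sqrt{\Delta_0}$. Every $v\in\R^D$ has a \emph{rounding} $\gamma\in\cO$ with $\|\gamma-v\|\le C_0$. Each $\gamma$ is a rounding of at most $2^{O(D)}$ points of $\Z^D$.
\end{enumerate}
\end{lemma}

\begin{proof}
The number of $v\in\Z^D$ with $h(v)\le c$ is at most
\[ 4^{cD}\Bigl(\sum_{t\in\Z}\max(1,|t|)^{-2}\Bigr)^D\le(5\cdot4^c)^D. \]
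If $h(\gamma/T)\le c$, then $h(\lfloor\gamma/T\rfloor)\le c+1$. A nonzero element of $\cO$ has norm at least $1$ in absolute value, so a half-open unit cube contains at most one element of $\cO$. This gives (a). The same count, applied to $v-\lfloor\gamma\rfloor$, gives the last claim of (b).

The dual lattice of $\cO$ is the inverse different. Its nonzero elements have norm at least $\Delta_0^{-D/2}$ in absolute value, and hence Euclidean length at least $\sqrt{D/\Delta_0}$. By Banaszczyk's theorem~\cite{Ban93}, the covering radius of a lattice in $\R^D$ times the minimum distance of its dual is at most $D/2$. This gives (b), even with $C_0/2$.
\end{proof}

\subsection{Weights and labels}

The coefficients of our check sums will be attached to the elements of a set of \emph{letters}. A \emph{type} is a nonzero formal combination of letters with coefficients in $\{0,\pm1\}$. Two types are \emph{opposite} if their sum is zero. Functions on letters are extended linearly to combinations.

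\begin{lemma}\label{lem:weights}
There is an absolute constant $c_*>0$ such that any set of at most $2^{c_*D}$ letters $\ell$ can be given small weights $\alpha(\ell)\in\cO$ with the following properties.
\begin{enumerate}
\item[(a)] If $\delta$ is a nonzero integer combination of letters whose coefficients have absolute values summing to at most $16$, then $\alpha(\delta)\ne0$.
\item[(b)] Let $\delta_1,\dots,\delta_r$, with $r\in\{3,4\}$, be types that involve at most $16$ letters in all, no two of them opposite. Then in some embedding at least $r-1$ of the numbers $\alpha(\delta_t)$ are positive.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider types as in (b). Two of them are proportional only if they are equal. So some real linear functional $f$ vanishes on $\delta_1$ and on no $\delta_t\ne\delta_1$. After negating $f$ if necessary, at most one $f(\delta_t)$ is negative. Adding a tiny positive multiple of $\langle\delta_1,\cdot\rangle$ makes at least $r-1$ values positive. Up to renaming letters there are finitely many configurations. We may therefore take $f$ to have integer values on letters, bounded by an absolute constant $F\ge1$.

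Put $\kappa=(2F+1)^{-16}/2$. We want vectors $v(\ell)\in\{-F,\dots,F\}^D$ such that, for any $16$ or fewer letters and any prescribed integers $f(\ell)\in[-F,F]$, at least $\kappa D$ coordinates $i$ have $v(\ell)_i=f(\ell)$ for all these letters. For random vectors each requirement fails with probability at most $e^{-\kappa D/4}$. Such vectors thus exist if $c_*$ is small enough, and the method of conditional expectations finds them in time $2^{O(D)}$.

Let $\alpha(\ell)$ be a rounding of $Av(\ell)$, where $A$ is a constant. It differs from $Av(\ell)$ by $A/16$ or more in at most $256C_0^2D/A^2$ coordinates. Choose $A$ to make this number less than $\kappa D/16$. For each $f$ as above there is then an embedding in which $|\alpha(\ell)-Af(\ell)|<A/16$ for all the letters concerned. In this embedding $f(\delta)\ge1$ implies $\alpha(\delta)>0$, for every $\delta$ as in (a) on those letters. Both claims follow.
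\end{proof}

Next we label the positions by a path in $\cO^d$ that uses few different steps. The middle part of the proof is Chang's covering argument~\cite{Cha02}.

\begin{lemma}\label{lem:labels}
There are distinct $z(j)\in\cO^d$, for $-8\le j\le n+8$, such that all components of $z(j)/M$ and of the steps $z(j+1)-z(j)$ are small, and at most $2^{c_*D/20}$ different steps occur.
\end{lemma}

\begin{proof}
Round each of the $d$ components of each point of the grid $([M]^D)^d$. By Lemma~\ref{lem:geometry}(b) we obtain at least $M^{dD}2^{-O(D)}\ge n+17$ points, if $C_1$ is large. Joining the roundings of adjacent grid points gives a connected graph. Let $\cB$ be the set of differences along its edges. Their components have $\|\cdot\|=O(1)$.

Put $Q=\lceil2^{c_*D/80}\rceil$. For $t=1,2,\dots$ choose $\cA_t\subseteq\cB$ maximal subject to two conditions: $|\cA_t|\le Q$, and the sums $a_1+\dots+a_t$ with $a_i\in\cA_i$ are all distinct. Stop when $|\cA_t|<Q$. Counting these sums by Lemma~\ref{lem:geometry}(a) gives $Q^{t-1}\le(2t)^{O(D)}$, so we stop at some $t=O(1)$. By maximality,
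\[ \cB\subseteq\cA_t+\sum_{i<t}(\cA_i-\cA_i). \]
We can thus replace each edge by a walk of $O(1)$ steps from $\bigcup_i\pm\cA_i$, adding the intermediate points to the graph.

The vertices of a connected graph can be ordered, in polynomial time, so that consecutive ones are at distance at most $3$~\cite{Sek60}. Take the first $n+17$ vertices in such an order. The number of different steps is at most $(2tQ+1)^3\le2^{c_*D/20}$.
\end{proof}

\subsection{The sketch}

For $z\in\K^d$ write $|z|^2=\sum_iz_i^2\in\K$. If $z\ne0$, this is positive in every embedding. We lift the labels to a paraboloid by setting
\[ X(j)=\bigl(z(j),|z(j)|^2\bigr)\in\cO^{d+1}. \]
We will meet combinations of $O(1)$ vectors $X(j)$ whose coefficients are integer polynomials of bounded size in $O(1)$ weights. For a suitable constant $C_3$, independent of $C_2$, every such vector $v$ satisfies $h(v_i/M)\le C_3$ for $i\le d$ and $h(v_{d+1}/M^2)\le C_3$. Call a vector of $\cO^{d+1}$ \emph{admissible} if it obeys these bounds.

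By Lemma~\ref{lem:geometry}(a), and since $C_2$ is large, there are at most $M^{(d+2)D}2^{O(D)}<p$ admissible vectors. A nonzero component of such a vector has norm at most $M^{2D}2^{O(D)}<p$ in absolute value, so its reduction is nonzero. By a union bound there is $\omega\in\F_p^{d+1}$ such that the map $\varphi(v)=\sum_i\omega_i\bar v_i$ satisfies
\begin{equation}\label{eq:lift}
\varphi(v)\ne0\quad\text{for every nonzero admissible }v.
\end{equation}

Let $\eta'=c_*\nu/20$, so that $q\le2^{c_*D/10}$. The \emph{letter} and the \emph{color} of a symbol $s$ at position $j$ are
\begin{align*}
\ell_j(s)&=\bigl(s,\ \ j\bmod9,\ \ (z(j+i)-z(j))_{|i|\le8}\bigr),\\
\chi_j(s)&=\bigl(\ell_j(s),\ \ (X(j+i)-X(j))_{|i|\le8},\ \ z(j)\bmod R\cO^d\bigr),
\end{align*}
where $R$ is an integer constant chosen in Lemma~\ref{lem:paired}. There are at most $9q\,2^{16c_*D/20}\le2^{c_*D}$ letters, and we give them the weights of Lemma~\ref{lem:weights}. By Lemma~\ref{lem:geometry}(a) there are at most $M^{32D}2^{O(D)}=n^{32/d}2^{O(D)}$ colors. Number them by distinct elements of a prime field of about this size.

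The sketch of $u\in[q]^n$ consists of the first eight power sums of the colors $\chi_j(u_j)$, together with
\[ F_1(u)=\sum_{j=1}^n\overline{\alpha(\ell_j(u_j))}\;\varphi(X(j)),\qquad F_2(u)=\sum_{j=1}^n\overline{\alpha(\ell_j(u_j))}\;\varphi(X(j))^2 \]
in $\F_p$. Its length is at most $(2+260/d)\log n+O(D)$. This is at most $(2+\eps)\log n$ if $\nu$ is small enough. For three bursts we omit $F_2$, which leaves at most $(1+\eps)\log n$ bits.

\subsection{When the errors do not pair up}

Suppose that $u,u'$ differ in $4$ bursts and have the same power sums of colors and the same value of $F_1$. They differ in at most $8$ positions, so some residue class modulo $9$ contains none of these. Divide $\Z$ into \emph{windows} of nine consecutive positions that begin in this residue class. Two adjacent positions where $u$ and $u'$ differ lie in the same window. Thus the differences occupy $r\le4$ windows, and $r\le3$ if there are only three bursts.

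Let these windows begin at $j_1,\dots,j_r$, and write $z_t=z(j_t)$ and $X_t=X(j_t)$. The type of window $t$ is
\[ \delta_t=\sum_j\bigl(\ell_j(u_j)-\ell_j(u'_j)\bigr), \]
where $j$ runs over the positions of the window with $u_j\ne u'_j$. The letters in this sum are distinct, so it is indeed a type. The \emph{class} of window $t$ is the pair
\[ \bigl((X(j_t+i)-X_t)_{0\le i\le8},\ \ z_t\bmod R\cO^d\bigr). \]
A color determines the letter and also the class of the window in which it occurs. By Fact~\ref{fact:newton}, $u$ and $u'$ have the same multiset of colors. Consequently \emph{the types of the windows in each class sum to zero}.

Let $c_{t,i}$ be the weight of the letter of $u$ at position $j_t+i$ minus that of $u'$, and let it be zero outside $[n]$. Put
\[ a_t=\sum_{i=0}^8c_{t,i}=\alpha(\delta_t),\qquad b_t=\sum_{i=0}^8c_{t,i}\bigl(X(j_t+i)-X_t\bigr). \]
By Lemma~\ref{lem:weights}(a), $a_t\ne0$. Since a letter records its position modulo $9$, each $c_{t,i}$ is a linear function of $\delta_t$. Summing class by class gives $\sum_ta_t=0$ and $\sum_tb_t=0$. Hence $F_1(u)-F_1(u')=\varphi(\sum_ta_tX_t)$, and \eqref{eq:lift} yields the exact equations
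\begin{equation}\label{eq:first}
\sum_{t=1}^ra_t=0,\qquad\sum_{t=1}^ra_tX_t=0 .
\end{equation}

\begin{lemma}\label{lem:unpaired}
We have $r=4$. After renumbering, windows $1,2$ have the same class and opposite types, and so do windows $3,4$.
\end{lemma}

\begin{proof}
Every class that occurs contains at least two windows, so $r\ge2$. If $r=2$, then \eqref{eq:first} gives $X_1=X_2$, which is false.

Suppose that $r\in\{3,4\}$ and no two types are opposite. By Lemma~\ref{lem:weights}(b) we may assume that $a_1,\dots,a_{r-1}$ are positive in some embedding. Expanding the squares and using \eqref{eq:first}, we get
\[ \sum_{t<r}a_t|z_t-z_r|^2=0. \]
But every term is positive in that embedding, a contradiction.

So two of the types are opposite. As all the types sum to zero and none is zero, $r=4$ and the other two are opposite as well. If there is just one class, we are done. Otherwise there are two classes of two windows each, and the types within each class are opposite.
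\end{proof}

In particular, the sketch without $F_2$ is a $3$-burst sketch.

\subsection{When the errors pair up}

\begin{lemma}\label{lem:paired}
If the constant $R$ is large enough, then $F_2(u)\ne F_2(u')$ in the situation of Lemma~\ref{lem:unpaired}.
\end{lemma}

\begin{proof}
Write $a=a_1$ and $a'=a_3$. Exchanging windows $3$ and $4$ if necessary, we may assume $a'\ne-a$. Equation \eqref{eq:first} reads
\begin{equation}\label{eq:chords}
a(X_1-X_2)+a'(X_3-X_4)=0 .
\end{equation}
Put $G=a(X_1+X_2)+2b_1$ and $G'=a'(X_3+X_4)+2b_3$. Factoring differences of squares within each pair of windows gives
\[ F_2(u)-F_2(u')=\varphi(X_1-X_2)\,\varphi(G)+\varphi(X_3-X_4)\,\varphi(G'). \]
Suppose that this is zero. Multiplying by $\overline{a'}$ and using \eqref{eq:chords}, we get $\varphi(X_1-X_2)\,\varphi(a'G-aG')=0$. Both arguments of $\varphi$ are admissible and the first is nonzero. By \eqref{eq:lift},
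\begin{equation}\label{eq:centers}
\frac G{2a}=\frac{G'}{2a'}.
\end{equation}

Assume first that $a'=a$. Then $\delta_3=\delta_1$ by Lemma~\ref{lem:weights}(a). Windows $1$ and $3$ thus have the same coefficients $c_{t,i}$. They also share a letter, so they have the same differences $z(j_t+i)-z_t$. It follows that $b_1$ and $b_3$ agree in their first $d$ components. Now \eqref{eq:chords} and \eqref{eq:centers} give $z_1-z_2=z_4-z_3$ and $z_1+z_2=z_4+z_3$. So $z_1=z_4$, a contradiction.

Now assume $a'\ne a$. For $(z,y)\in\K^d\times\K$ let $\Gamma(z,y)=y-|z|^2$. The vector $G/(2a)$ is the average of the points $X(j_1+i)$ and $X(j_2+i)$, each taken with coefficient $c_{1,i}/(2a)$. Hence $\Gamma(G/(2a))$ is the formal variance of the corresponding labels. Writing $s_i=z(j_1+i)-z_1=z(j_2+i)-z_2$, we have
\[ \Gamma\Bigl(\frac G{2a}\Bigr)=\frac{|z_1-z_2|^2}4+V,\qquad\text{where}\quad V=\sum_i\frac{c_{1,i}}a|s_i|^2-\Bigl|\sum_i\frac{c_{1,i}}as_i\Bigr|^2. \]
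Define $V'$ in the same way for windows $3$ and $4$. Apply $\Gamma$ to \eqref{eq:centers} and substitute $z_3-z_4=-(a/a')(z_1-z_2)$. This gives
\[ a^2(a'^2-a^2)\,|z_1-z_2|^2=4a^2a'^2(V'-V). \]
The right side is a polynomial of bounded size in weights and components of steps. It is therefore small, and its norm is at most $2^{C_4D}$ in absolute value, with $C_4$ independent of $R$. On the left, $z_1-z_2$ is a nonzero element of $R\cO^d$, since windows $1$ and $2$ have the same class. So the left side is a nonzero element of $R^2\cO$, and its norm is at least $R^{2D}$ in absolute value. Any $R$ with $R^2>2^{C_4}$ gives a contradiction.
\end{proof}

\subsection{Computing the sketch}

To complete the proof of Theorem~\ref{thm:burst} we must compute these objects. We can afford time $M^{O(D)}=n^{O(1)}$.

Each step of the tower has the form $\K_i=\K_{i-1}(\sqrt{\beta_i})$, with $\beta_i$ a small algebraic integer of $\K_{i-1}$. To see this, note that conjugation over $\K_{i-1}$ exchanges the embeddings of $\K_i$ in pairs. Take a vector $v$ with entries $\pm2C_0$ that is negated by this exchange. Lemma~\ref{lem:geometry} holds for $\K_i$ too, so $v$ has a rounding $\gamma$. If $\gamma'$ is its conjugate, then $\|\gamma-\gamma'-2v\|\le2C_0$. Thus $\gamma\ne\gamma'$, and we can take $\beta_i=(\gamma-\gamma')^2$.

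Given the $\beta_i$, we represent elements in the basis of products of the $\sqrt{\beta_i}$. Arithmetic, tests of integrality, approximation of the embeddings, and root finding~\cite{Len83} then take polynomial time. The norm of each $\beta_i$ is less than $p$ in absolute value, so elements of $\cO$ have $p$-integral coordinates. Reduction to $\F_p$ is obtained by taking successive square roots modulo $p$.

The algebraic integers with $h\le c$ in such a field can be listed in time $2^{O((c+1)D)}$. Indeed, each of them is a root of a monic quadratic whose coefficients are integers of the preceding field with $h\le2c+1$. We list these coefficients recursively, solve all the quadratics, and discard the roots with $h>c$. It is harmless to keep some roots with $h\le c+1$, so approximate values of $h$ suffice. At each level $c+1$ doubles and the degree halves, so Lemma~\ref{lem:geometry}(a) bounds every list by $2^{O((c+1)D)}$. Taking $c=\log M+O(1)$, we find all the roundings we need by search. The constructions of Lemmas~\ref{lem:weights} and~\ref{lem:labels} then run in polynomial time.

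Finally, the same lists let us enumerate all totally real towers of degree $D$ with small $\beta_i$. There are $\prod_i2^{O(2^i)}=2^{O(D)}$ of them. We run the construction for each tower and each $\omega\in\F_p^{d+1}$, abandoning any run that fails or exceeds the time bound valid for the correct tower. Every component of the resulting sketch is a sum over positions. We can therefore test whether it is a burst sketch by checking the polynomially many patterns of differences. We keep the first sketch that passes the test and has the required length. This proves Theorem~\ref{thm:burst}, and with it Theorem~\ref{thm:two}.

\section{Codes for three and four deletions}\label{sec:three}

Two strings confusable under $k$ deletions can differ in $2k$ places. We now show that $k\log n+O(1)$ bits of sketch reduce this number to $k$. The plan is to derive from the cuts a sequence of integers in which every deletion lowers exactly one entry, by exactly one.

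Apply Theorem~\ref{thm:parse} with $K=2k+1$, and fix a seed that is stable for $x$. Set $p_j(z)=0$ for $j\le0$ and $p_j(z)=|z|$ for $j>m$. Consider a deletion from a string $z$ within edit distance $2k$ of $x$, and let $j^*$ be as in the proof of Lemma~\ref{lem:bursts}. The cut $p_j$ is unchanged for $j<j^*$ and drops by $1$ for $j>j^*$. The cut $p_{j^*}$ changes by at most $N/2$.

We control this last change by averaging. Let $\zeta=\lceil N\rceil/(\lceil N\rceil+1)$, and let $(\omega_t)_{t\in\Z}$ be the probability distribution proportional to $\zeta^{|t|}$. The tails $\omega_{>t}=\sum_{s>t}\omega_s$ and $\omega_{<t}=\sum_{s<t}\omega_s$ are both at least $N\omega_t$. Put
\[ P_j(z)=\sum_{t\in\Z}\omega_t\,p_{j+t}(z). \]
This rational number can be computed in polynomial time. If $t=j^*-j$, the deletion lowers $P_j$ by an amount $\delta=\omega_{>t}+y\omega_t$ with $|y|\le N/2$. Hence
\begin{equation}\label{eq:soft}
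0\le\delta\le2\omega_{>t}\qquad\text{and}\qquad0\le1-\delta\le2\omega_{<t}.
\end{equation}
Let $T=\lceil N\log^2n\rceil$. Then $\delta\le2\zeta^T$ if $t\ge T$, and $1-\delta\le2\zeta^T$ if $t\le-T$. Here $\zeta^T$ is smaller than any fixed inverse power of $n$.

Add to the seed a uniformly random multiple $\psi\in[0,1)$ of $1/U$, where $U=n^{O(k)}$ is a sufficiently large power of two. By a union bound, with probability at least $3/4$, no number $P_j(z)+\psi$ with $j\in[m]$ and $z$ within distance $2k$ of $x$ is within $1/U$ of an integer. More than half of the extended seeds are thus stable and have this property. Fix such a seed.

Let $m'=\lfloor m/(2T)\rfloor$. Define $Q_0(z)=0$, $Q_{m'+1}(z)=|z|$, and
\[ Q_i(z)=\lfloor P_{2Ti}(z)+\psi\rfloor\qquad(1\le i\le m'). \]

\begin{lemma}\label{lem:unit}
A deletion from a string within distance $2k$ of $x$ lowers exactly one of the differences $Q_{i+1}-Q_i$, $0\le i\le m'$, by $1$, and leaves the others unchanged. For this $i$, the blocks changed by the deletion have indices in $[2Ti-T,\,2Ti+3T)$.
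\end{lemma}

\begin{proof}
By \eqref{eq:soft}, each $Q_i$ with $1\le i\le m'$ drops by $0$ or $1$. By the choice of $\psi$, it drops by $0$ if $2Ti\le j^*-T$ and by $1$ if $2Ti\ge j^*+T$. At most one $i$ satisfies neither condition. Also $Q_0$ drops by $0$ and $Q_{m'+1}$ by $1$. So the drops form a run of zeros followed by a run of ones. If $i$ is the index of the last zero, then $2Ti-T<j^*<2Ti+3T$. Only blocks $j^*-1$ and $j^*$ change.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
The first part of the sketch consists of the $k$ sums
\[ \sum_{i=0}^{m'}\bigl(Q_{i+1}(x)-Q_i(x)\bigr)\,i^e,\qquad e=1,\dots,k, \]
modulo a prime between $n$ and $2n$. For the second part, keep only every $4T$th cut. Let $\hat u(x)$ record the lengths and fingerprints of the resulting merged blocks, as in Section~\ref{sec:tobursts}. Its alphabet still has size $n^{O(\eta)}$. For small $\eta$ we can therefore take the $k$-burst sketch of $\hat u(x)$ given by Theorem~\ref{thm:burst}. For $k\in\{3,4\}$ it has at most $(k-2+\eps/2)\log n$ bits.

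Suppose that $x'\ne x$ shares a subsequence $y$ of length $n-k$ with $x$, and that the first parts of their sketches agree. Lemma~\ref{lem:unit} assigns a multiset of $k$ indices $i$ to the deletions leading from $x$ to $y$, and another to those leading from $x'$ to $y$. These multisets have the same first $k$ power sums, so they are equal by Fact~\ref{fact:newton}. The blocks of $x$ and $x'$ thus differ only within $k$ intervals of $4T$ indices. Each such interval meets at most two merged blocks, and these are adjacent. Moreover $\hat u(x)\ne\hat u(x')$, by the argument of Lemma~\ref{lem:bursts}. So $\hat u(x)$ and $\hat u(x')$ differ in $k$ bursts, and the second part of the sketch separates them.

We have obtained a seeded sketch of $(2k-2+\eps/2)\log n+O(1)$ bits, and Lemma~\ref{lem:reduce} completes the proof.
\end{proof}

\end{document}
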